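\documentclass[10pt,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}
\newcommand{\Z}{\mathcal Z}
\newcommand{\B}{\mathcal B}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\title[Soliton fission in a slowly varying medium]{Soliton fission in a slowly varying medium\\ for generalized KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We determine the final state of a generalized Korteweg--de Vries soliton that meets a medium varying on a long scale $\ve^{-1}$, in space or in time. The solution converges in $H^1(\R)$ to the sum of an outgoing soliton and an exact solution of the constant coefficient equation, whose data we compute. For the quadratic nonlinearity this proves soliton fission. The number of new solitons is asymptotic to an explicit constant times $\ve^{-1/2}$, and their speeds follow a Weyl law. For the cubic nonlinearity we find a sharp threshold for the creation of solitons. For the quartic one, the solution scatters modulo the soliton.
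\end{abstract}
\maketitle

\section{Introduction and Main Results}

This paper concerns perturbations of the \emph{generalized Korteweg--de Vries equation} (gKdV)
\be\label{gKdV}
u_t+(u_{xx}+u^m)_x=0\quad\hbox{in }\R_t\times\R_x,\qquad m=2,3,4,
\ee
for a real function $u$. Equation \eqref{gKdV} is globally well posed in $H^1(\R)$ \cite{KPV}. It has the \emph{solitons} $Q_c(x-ct-x_0)$, $c>0$, where
\[
Q_c(y)=c^{\frac1{m-1}}Q(\sqrt c\,y),\qquad Q''-Q+Q^m=0,\qquad Q\in H^1(\R)\hbox{ even and positive}.
\]

\subsection{The problem and its history}
Suppose that the coefficient of the nonlinearity changes by an amount of order one over a distance, or a time, of order $\ve^{-1}$. The formal theory of Karpman--Maslov \cite{KM}, Kaup--Newell \cite{KN} and Knickerbocker--Newell \cite{KnN} predicts that a soliton adjusts its shape to the medium and leaves behind a \emph{shelf} of height $\ve$ and length $\ve^{-1}$.

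Wright \cite{W} pointed out that \emph{new solitons} may be produced in this process. Formal and numerical studies by El--Grimshaw \cite{EG} and Grimshaw--Pudjaprasetya \cite{GP} indicate that they come out of the shelf, on a time scale much longer than the interaction. In \cite{Mu1}, Mu\~noz singled out a proof of this phenomenon as lying beyond the available methods. He also asked whether the solution scatters modulo the soliton.

We prove here that the new solitons exist, we count them, and we compute their speeds.

\subsection{Setting and hypotheses}
We treat together the space dependent model of \cite{Mu1} and the time dependent model of the physical literature:
\begin{align}
&u_t+(u_{xx}-\la u+a(\ve x)u^m)_x=0,\qquad 0<\la<1,\tag{S}\\
&u_t+(u_{xx}+a(\ve t)u^m)_x=0.\tag{T}
\end{align}
The profile $a$ need not be monotone. We assume that, for some $\ga_0>0$,
\be\label{H1}
a\in C^\infty(\R),\qquad \inf a>0,\qquad a(-\infty)=1,\qquad |a^{(k)}(s)|\le K_ke^{-\ga_0|s|}\quad(k\ge1),
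\ee
and we put $a_\infty=a(+\infty)$. In case (S) we replace $u(t,x)$ by $u(t,x-\la t)$, and we use this frame throughout. Both models become
\be\label{eq}
u_t+(u_{xx}+b(\ve t,\ve x)u^m)_x=0,\qquad
b(\tau,X)=\begin{cases}a(X-\la\tau)&\hbox{in case (S)},\\ a(\tau)&\hbox{in case (T)}.\end{cases}
\ee
The incoming soliton is $Q(x-t)$. For fixed $X$ and $\tau\to+\infty$, $b$ tends to $b_0:=1$ in case (S), and to $b_0:=a_\infty$ in case (T). The \emph{outgoing equation} is
\be\label{out}
W_t+(W_{xx}+b_0W^m)_x=0.
\ee

As in \cite{Mu1,Mu2}, the scaling $C$ and the slow position $P$ of the soliton obey
\be\label{ode}
C'=\frac{4C}{b}\Big(\frac{b_\tau}{5-m}+\frac{Cb_X}{m+3}\Big),\qquad P'=C,\qquad (C,P-\tau)\to(1,0)\ \hbox{ as }\tau\to-\infty,
\ee
with $b$ evaluated at $(\tau,P(\tau))$. A contraction argument near $\tau=-\infty$ gives a unique solution. In case (T), $C=a^{4/(5-m)}$. Let $c_\infty=\lim_{\tau\to+\infty}C$. In case (S) we assume that the soliton leaves the inhomogeneity:
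\be\label{H2}
(C,P)\hbox{ is global},\qquad c_\infty\hbox{ exists in }(0,\infty),\qquad c_\infty\ne\la .
\ee
This holds for every $a$ if $\la\le\la_0:=\frac{5-m}{m+3}$, because $b^{-\frac2{m-1}}C^{\frac2{m-1}-\frac12}(\la_0C-\la)$ is a first integral. For the increasing profiles of \cite{Mu2} it holds for all $\la\in(0,1)$ but one. Let $b^+=\lim_{\tau\to+\infty}b(\tau,P(\tau))$. Then $b^+=a_\infty$, except when the soliton is reflected (case (S), $c_\infty<\la$), and then $b^+=1$.

The integral of the modulated soliton is
\[
\ell(\tau)=b(\tau,P(\tau))^{-\frac1{m-1}}C(\tau)^{\frac1{m-1}-\frac12}\int_\R Q .
\]
The \emph{shelf profile} $S:\R\to\R$ records what is lost per unit length:
\be\label{S}
S(P(\tau)):=-\frac{\ell'(\tau)}{C(\tau)}=\frac{\ell}{Cb}\Big(\frac{b_\tau}{5-m}+\frac{3Cb_X}{m+3}\Big).
\ee
It is smooth, and it decays exponentially with all its derivatives. It has the sign of $a'$ in case (T), and also in case (S) as long as $C>\la$.

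\subsection{Previous rigorous results}
Dejak--Sigal \cite{DS} and Holmer \cite{Ho} justified modulation laws for KdV solitons in slowly varying potentials, on long finite time intervals. The global theory is due to Mu\~noz. For (S), with $a$ increasing from $1$ to $2$, he constructed the solution that is a pure soliton at $t=-\infty$. He showed that it stays within $K\ve^{1/2}$ of a refracted or reflected soliton, and converges to a soliton in a half line moving with it \cite{Mu1,Mu2}. In \cite{Mu3} he bounded the remaining defect from below by $\ve^{1+\delta}/K$.

These results do not say what the defect is made of. In \cite{Mu2,Mu3} the presence of small solitons is left open for $m=2$, and their absence is conjectured for $m=3,4$.

\subsection{Main results}
Write $\jb s=(1+s^2)^{1/2}$ and $s_\pm=\max(\pm s,0)$. For an integer $p\ge1$, let $\Z^p$ be the space with norm
\[
\|f\|_{\Z^p}=\|f\|_{H^{2p}}+\|\jb{\ve x}^pf\|_{L^2}.
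\]
Hypothesis \eqref{H1}, and \eqref{H2} in case (S), are in force from now on. The first theorem describes the solution at $t=+\infty$ on the whole line.

\begin{thm}[Nonlinear scattering]\label{T1}
Let $m=2,3$ or $4$, $p\ge1$ and $\delta>0$. There are $K,\ga_*,\ve_0>0$ with the following property. For $0<\ve<\ve_0$ there exist a solution $u\in C(\R,\Z^p)$ of \eqref{eq}, a solution $W\in C(\R,\Z^p)$ of \eqref{out}, and a soliton
\[
R^+(t,x)=(b^+)^{-\frac1{m-1}}Q_{c^+}(x-c^+t-x^+),\qquad |c^+-c_\infty|\le K\ve,
\]
such that:
\begin{enumerate}
\item \emph{Incoming soliton.} $\|u(t)-Q(\cdot-t)\|_{H^1(\R)}\to0$ as $t\to-\infty$.
\item \emph{Final state.} For all $t\ge K\ve^{-1}|\log\ve|$,
\be\label{scat}
\|u(t)-R^+(t)-W(t)\|_{H^1(\R)}\le e^{-\ga_*\ve t}.
\ee
\item \emph{Outgoing data.}
\be\label{data}
\|W(0)-\ve S(\ve\,\cdot)\|_{\Z^p}\le\ve^{\frac32-\delta}.
\ee
\end{enumerate}
\end{thm}

\begin{rem}
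Suppose, in case (S), that $a$ also satisfies the hypotheses of \cite{Mu1}: $a'>0$, $a_\infty=2$ and $|(a^{1/m})'''|\le K(a^{1/m})'$. By \cite[Theorem 3.1]{Mu1}, only one $H^1$ solution has property (1). Hence $u$ is the solution studied in \cite{Mu1,Mu2,Mu3}.
\end{rem}

In the next two statements, $u$ is given by Theorem \ref{T1} with $p=10$ and $\delta=\frac1{20}$. The following is our main result.

\begin{thm}[Fission of the KdV soliton]\label{T2}
Let $m=2$. There are an integer $N=N_\ve\ge0$, speeds $c_1>\dots>c_N>0$ and shifts $x_j$ such that
\be\label{resol}
u(t,x)=R^+(t,x)+\sum_{j=1}^{N}b_0^{-1}Q_{c_j}(x-c_jt-x_j)+\mathcal R(t,x),
\ee
where $\sup_{x\ge\sigma t}|\mathcal R(t,x)|\to0$ as $t\to+\infty$, for every $\sigma>0$. Put $U=\frac13b_0S$. As $\ve\to0$ the following holds.
\begin{enumerate}
\item \emph{Number of new solitons.}
\[
\sqrt\ve\,N_\ve\longrightarrow\frac1\pi\int_\R U_+^{1/2}\,dX .
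\]
\item \emph{Distribution of the speeds.} For every $s\ge0$,
\[
\sqrt\ve\,\#\{j: c_j>\ve s\}\longrightarrow\frac1\pi\int_\R\Big(U-\frac s4\Big)_+^{1/2}dX .
\]
\item \emph{Individual speeds.} Let $-e_1<-e_2<\cdots$ be the negative eigenvalues of $-\ve\partial_X^2-U$, and complete the lists $(c_j)$, $(e_j)$ with zeros. Then $\sup_j|c_j-4\ve e_j|\le\ve^{5/3}$.
\item \emph{Partition of the mass.}
\[
\frac1\ve\sum_{j=1}^N\|b_0^{-1}Q_{c_j}\|_{L^2}^2\longrightarrow\int_\R S_+^2,\qquad
\frac1\ve\lim_{t\to+\infty}\|\mathcal R(t)\|^2_{L^2(\R)}\longrightarrow\int_\R S_-^2 .
\]
\end{enumerate}
\end{thm}

\begin{rem}
In case (T) one has $C=a^{4/3}$ and $S(P)=2a'a^{-8/3}$, so that
\[
\sqrt\ve\,N_\ve\longrightarrow\frac1\pi\sqrt{\frac{2a_\infty}3}\int_\R (a')_+^{1/2}\,d\tau .
\]
Thus fission occurs as soon as $a$ increases somewhere, even if it returns to its initial value.
\end{rem}

\begin{rem}
In the setting of \cite{Mu1,Mu2,Mu3}, $S$ is positive near $-\infty$, so the limit in (1) is positive. The question of scattering modulo the soliton therefore has a negative answer for $m=2$. If the soliton is refracted, then $S>0$ everywhere, and the new solitons carry all but a fraction $o(1)$ of the mass of the defect. In the original frame of (S) they move to the left, with velocities $c_j-\la$.
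\end{rem}

The higher powers behave differently.

\begin{thm}[Cubic threshold and quartic scattering]\label{T3}
For $\ve$ small enough, the following holds.
\begin{enumerate}
\item Let $m=3$. Suppose that $S$ does not change sign, and put $\alpha=\sqrt{b_0}\,|1-(b^+)^{-1/2}|$. Assume one of the following:
\begin{enumerate}
\item $\alpha<\frac12$;
\item $\alpha-\frac12\notin\mathbb Z$, and $|S|$ has a single hump (it is first nondecreasing, then nonincreasing).
\end{enumerate}
Then exactly $N=\lfloor\alpha+\frac12\rfloor$ solitons, and no breathers, are created. More precisely, for suitable signs,
\[
\lim_{t\to+\infty}\Big\|u(t)-R^+(t)-\sum_{j=1}^N\pm b_0^{-1/2}Q_{c_j}(\cdot-c_jt-x_j)\Big\|_{L^\infty(\R)}=0,
\]
and the numbers $\ve^{-2}c_j$ have distinct positive limits as $\ve\to0$.
\item Let $m=4$. There is $w^+\in H^1(\R)$ such that
\[
\lim_{t\to+\infty}\|u(t)-R^+(t)-e^{-t\partial_x^3}w^+\|_{H^1(\R)}=0 .
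\]
\end{enumerate}
\end{thm}

\begin{rem}
For smooth profiles, this confirms the conjecture of \cite{Mu2,Mu3} when $m=4$. It also confirms it for a refracted cubic soliton with $a_\infty=2$, where $\alpha=1-2^{-1/2}$. But the value of $a_\infty$ matters. In case (S) with $m=3$ and $\la=\frac13$, one has $C\equiv1$ and $S(X)=-\sqrt2\pi\frac d{dX}a^{-1/2}(\frac23X)$. If $a^{-1/2}$ is an affine function of $\tanh$, then $S$ has a single hump. No soliton is created for $1<a_\infty<4$, and exactly one for $a_\infty>4$.
\end{rem}

\begin{rem}[What is not proved]
Model (S) with $\la=0$ is not covered, since the shelf then stays inside the inhomogeneity. The borderline case $c_\infty=\la$ is also excluded. For $m=2$ we claim pointwise decay of $\mathcal R$ only in the regions $x\ge\sigma t$. Elsewhere, \eqref{scat} reduces the question to the integrable equation.
\end{rem}

\subsection{Sketch of proof}
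For $m=2$ the shelf has mass of order $\ve$, and each new soliton has mass $O(\ve^{3/2})$. The solitons cannot appear before times of order $\ve^{-2}$, and the equation is never exactly integrable. We therefore do not try to follow their formation with an approximate solution. We construct instead a \emph{nonlinear wave operator} between \eqref{eq} and \eqref{out}.

This is possible because two rates are different. The influence of the medium on the shelf decays like $e^{-\ga\ve t}$. The flow of \eqref{out} near the shelf separates trajectories at most like $e^{K\ve^{9/8}t}$. The second bound must hold for all time, also after the shelf has broken up. For $m=2$, the usual bounds from mass and energy give only the rate $K\ve$, which is not enough. We gain the missing power from the bottom of the spectrum of the Lax operator (Lemma \ref{apriori}).

Several tools are borrowed. The coupling of an exponentially weighted norm near the soliton with an unweighted norm is due to Pego and Weinstein \cite{PW}. The first order corrector is a version of the one in \cite{Mu1}. The weighted identities are those of Kato \cite{Ka}, the Riccati substitution is that of Miura \cite{Mi}, and the compactness argument at $t=-\infty$ follows Martel \cite{Ma1}.

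Section \ref{s2} collects linear and energy estimates. Section \ref{s3} controls the solution near the soliton, and Section \ref{s4} describes the shelf. The wave operator is built in Section \ref{s5}. The main theorems are proved in Section \ref{s6}.

\section{Preliminaries}\label{s2}

\subsection{Notation}
We always write $\tau=\ve t$, and a dot denotes $d/dt$. Constants $K$ may depend on $a,\la,m$ and on the regularity and weight indices. They never depend on $\ve$ or on the initial time $t_0$ chosen below. Each statement holds for $\ve$ small in terms of these indices, of which only finitely many are used.

Let $I=[c_0,2\sup C]$ with $c_0=\frac12\inf C$, and let $\mu=\frac1{10}\sqrt{c_0}$. For $c\in I$, the function $Q_c$ and its derivatives in $y$ and $c$ are $O(e^{-9\mu|y|})$. Put
\[
\|f\|_k=\|e^{\mu y}f\|_{H^k},\qquad \|f\|_{k,*}=\|\cosh(\mu y)f\|_{H^k},
\]
and call $H^k_\mu$ the space with the first norm. The usual tame product estimate, applied on unit intervals, gives for $k,j\ge1$
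\be\label{moser}
\|hf^j\|_k\le K\|h\|_{W^{k,\infty}}\|f\|_{L^\infty}^{j-1}\|f\|_k .
\ee
We also use the interpolation inequality
\be\label{interp}
\|f\|_{\Z^p}\le K\|f\|_{L^2}^{1-p/p'}\|f\|_{\Z^{p'}}^{p/p'},\qquad p<p'.
\ee

Along the curve $(\tau,P(\tau))$, the argument of $a$ tends to infinity linearly as $\tau\to\pm\infty$. In case (S) this follows from $\la<1$ and \eqref{H2}. So we can fix $\ga>0$ such that, with
\[
E=e^{-\ga|\tau|},\qquad \tilde E=\min(1,e^{\ga\tau}),
\]
one has, for every derivative $\partial^n$ of order $n\ge1$ and every $j\ge0$,
\be\label{decay}
|\partial^n b(\tau,X)|\le KE^3e^{\ga_0|X-P(\tau)|},\qquad |S^{(j)}(X)|\le Ke^{-3\ga|X|/c_0}.
\ee
Let $\nu=\min(\ga_0,\ga/(2\max I))$. Since $|a(s)-1|\le Ke^{\nu s}$, and $\la>0$ in case (S), there is $\ga_1\in(0,\ga)$ such that
\be\label{bb0}
|b(\tau,X)-b_0|\le Ke^{-4\ga_1\tau}(1+e^{\nu X}),\qquad\tau\ge0 .
\ee
Finally, set
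\[
\eta=\frac{\ga_1}{100},\qquad T_\ve=\frac{20|\log\ve|}{\ga_1\ve},\qquad\hbox{so that}\quad e^{-\ga_1\ve T_\ve}=\ve^{20},\quad e^{\eta\ve T_\ve}=\ve^{-1/5}.
\]

\subsection{Cauchy problem and energy estimates}
We work with smooth solutions until the final passage to the limit. Schwartz data give a unique Schwartz solution of \eqref{eq}, which continues as long as its $H^2$ norm is bounded. If the data lie in every $H^k_\mu$, then so does the solution at later times. These facts follow from the energy method of \cite{Ka}, in which the smooth coefficient $b$ adds only lower order terms. Schwartz solutions of \eqref{out} are global \cite{Ka,KPV}.

Consider the forced equation
\be\label{forced}
w_t+w_{xxx}+(bw^m)_x=G,
\ee
where $b$ is either $b(\ve t,\ve x)$ or the constant $b_0$.

\begin{defn}
A function $w$ is \emph{slow} on a time interval if, for all $s\le t$ in that interval,
\[
\|w(t)\|_{L^\infty}\le K\ve^{3/4},\qquad \ve^{\frac34(m-2)}\int_s^t\|w_x\|_{L^\infty}\le K+K\ve^{9/8}(t-s).
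\]
\end{defn}

\begin{lem}[Growth of slow solutions]\label{growth}
Let $w$ be a slow Schwartz solution of \eqref{forced}.
\begin{enumerate}
\item For $s,t$ in either order,
\be\label{gr}
\|w(t)\|_{\Z^p}\le Ke^{\eta\ve|t-s|}\|w(s)\|_{\Z^p}+K\Big|\int_s^te^{\eta\ve|t-t'|}\|G(t')\|_{\Z^p}dt'\Big| .
\ee
\item For $t\ge s$, \eqref{gr} also holds for the norm $\|e^{\nu\ve x}\cdot\|_{L^2}$.
\item Let $\hat w$ be a second slow solution, with forcing $\hat G$. Then \eqref{gr} holds for $w-\hat w$ and $G-\hat G$ in the $L^2$ norm, with $\eta\ve$ improved to $K\ve^{9/8}$.
\end{enumerate}
\end{lem}

The proof is in Appendix \ref{AA}.

\subsection{Spectral properties of the linearized operator}
Let $\B_c=\partial_y(-\partial_y^2+c-mQ_c^{m-1})$, acting on $H^0_\mu$. Its generalized kernel is spanned by $Q_c'$ and $\partial_cQ_c$. Let $\Pi_c$ be the projection along this plane onto
\[
\Big\{f:\ \int_\R fQ_c=\int_\R f(y)\Big(\int_{-\infty}^y\partial_cQ_c\Big)dy=0\Big\}.
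\]
It commutes with $\B_c$ and is smooth in $c$.

\begin{lem}[Pego--Weinstein]\label{PW}
There is $\omega>0$ such that, for $k\ge1$, $c\in I$ and $t>0$,
\[
\|e^{t\B_c}\Pi_cf\|_k\le Ke^{-\omega t}\min\big(\|f\|_k,\ t^{-1/2}\|f\|_{k-1}\big).
\]
\end{lem}

\begin{proof}
For $k=1$, fixed $c$, and any weight exponent in $(0,\sqrt{c/3})$, this is \cite[Theorem 4.2]{PW}. The hypothesis of that theorem reduces to the absence of nonzero eigenvalues of $\B_c$ in $L^2$, which could only be purely imaginary. This is proved in \cite{PW} for $m=2,3$. For $m=4$ it follows from the virial identity of Martel \cite{Ma2}; see \cite[Section 1]{KoM}.

After conjugation by $e^{\mu y}$, the symbol of $-\partial_y^3+c\partial_y$ has real part $-3\mu\xi^2-\mu(c-\mu^2)$. This operator therefore smooths like the heat equation, and the rest of $\B_c$ has order one. Duhamel's formula gives the bound for every $k$ when $t\le1$. Composing with the case $k=1$ gives it for $t\ge1$. For uniformity in $c$, rescale to $c=1$ and interpolate between the two extreme values of the weight exponent $\mu/\sqrt c$.
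\end{proof}

In particular $\B_c-(1-\Pi_c):H^{k+3}_\mu\to H^k_\mu$ is invertible, and its inverse is smooth in $c$.

\begin{lem}[Slowly varying scaling]\label{lin}
Let $c:[t_0,T]\to I$ be $C^1$, with $|\dot c|\le\ve^{1/2}$. Let $f$ be $C^1$ in time with values in every $H^k_\mu$. Suppose that $\Pi_cf=f$ and $\Pi_c(f_t-\B_cf-g)=0$. Then, for $k\ge1$,
\[
\sup_{[t_0,T]}E^{-1}\|f\|_k\le K\big(E^{-1}\|f\|_k\big)(t_0)+K\sup_{[t_0,T]}E^{-1}\|g\|_{k-1}.
\]
\end{lem}

\begin{proof}
Differentiating $f=\Pi_cf$ gives $f_t=\B_cf+\Pi_cg+\dot c(\partial_c\Pi_c)f$. Fix $t$. Write Duhamel's formula on $[t_0,t]$ for the frozen operator $\B_{c(t)}$, and apply $\Pi_{c(t)}$. Since $\|(\B_{c(s)}-\B_{c(t)})f\|_{k-1}\le K\ve^{1/2}(t-s)\|f\|_k$, Lemma \ref{PW} yields
\[
\|f(t)\|_k\le Ke^{-\omega(t-t_0)}\|f(t_0)\|_k+K\int_{t_0}^t\frac{e^{-\omega(t-s)}}{\sqrt{t-s}}\Big[\ve^{1/2}(1+t-s)\|f(s)\|_k+\|g(s)\|_{k-1}\Big]ds .
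\]
Now use $E(\ve s)\le e^{\ga\ve(t-s)}E(\ve t)$ and absorb the term with $\ve^{1/2}$.
\end{proof}

\section{Construction of a soliton-like solution}\label{s3}

\subsection{Decomposition of the solution}
Fix $t_0<0$ such that $E(\tau_0)\le\ve^2$, where $\tau_0=\ve t_0$. In Sections \ref{s3}--\ref{s5}, $u$ is the solution of \eqref{eq} with
\[
u(t_0,x)=b(\tau_0,P(\tau_0))^{-\frac1{m-1}}Q_{C(\tau_0)}\big(x-\ve^{-1}P(\tau_0)\big).
\]
We let $t_0\to-\infty$ in Section \ref{s6}.

For parameters $(\tau,X,c)$, with $b$ and its derivatives evaluated at $(\tau,X)$, define
\be\label{F}
R=b^{-\frac1{m-1}}Q_c(y),\qquad F=\frac{b_\tau+cb_X}{(m-1)b}R-b_X(yR^m)_y,\qquad (1-\Pi_c)F=:f_1\partial_cR-f_2R_y .
\ee
Pair the last identity with $R$. We have
\[
\int R\,\partial_cR=\frac{5-m}{4(m-1)c}\int R^2,\qquad \int R(yR^m)_y=\frac1{m+1}\int R^{m+1}=\frac{2c}{(m+3)b}\int R^2 .
\]
It follows that $f_1=\frac{4c}b(\frac{b_\tau}{5-m}+\frac{cb_X}{m+3})$, which is the right-hand side of \eqref{ode}.

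By the implicit function theorem there are $C^1$ functions $c(t),\rho(t)$ such that, with parameters $(\ve t,\ve\rho(t),c(t))$,
\[
u(t,x)=R(y)+z(t,y),\qquad y=x-\rho(t),\qquad \Pi_{c}z=z .
\]
At $t_0$ we have $z=0$, $c=C$ and $\ve\rho=P$. The decomposition persists while $\|z\|_0$ is small and $c$ is interior to $I$. We write $w(t,x)=z(t,x-\rho(t))$ for the remainder in the fixed frame.

Let $\beta=b(\tau,\ve\rho)$ and $\beta_1=b_X(\tau,\ve\rho)$. Since $R_{yy}+\beta R^m=cR$, the function $w$ solves \eqref{forced} with $b=b(\ve t,\ve x)$ and forcing $G(t,y)$, where
\begin{align}
G&=(\dot\rho-c)R_y-\dot c\,\partial_cR+\ve F-(mQ_c^{m-1}z)_y+g_0,\label{G}\\
g_0&=\frac{\ve(\dot\rho-c)\beta_1}{(m-1)\beta}R-\big[b(R+z)^m-bz^m-(\beta+\ve\beta_1y)R^m-m\beta R^{m-1}z\big]_y .\nonumber
\end{align}
Equivalently,
\be\label{zeq}
z_t=\B_cz+(\dot\rho-c)R_y-\dot c\,\partial_cR+\ve F+g,\qquad g=g_0+(\dot\rho-c)z_y-(bz^m)_y .
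\ee

\subsection{Estimates near the soliton}
Our first bootstrap assumption, on an interval $[t_0,T]$, is
\be\label{B1}
\|z\|_1+\|w\|_{L^\infty}+|c-C|+\jb\tau^{-1}|\ve\rho-P|\le\ve^{1/2}.
\ee

\begin{prop}\label{inner}
Assume \eqref{B1}. Then on $[t_0,T]$, for $k\ge1$,
\be\label{in1}
\|z\|_k+\|G\|_{k,*}+|\dot c|+|\dot\rho-c|+|\dot\beta|\le K\ve E,
\ee
\be\label{in2}
\|g\|_{k-1}+\|g_0\|_{k-1,*}+|\dot c-\ve f_1|+|\dot\rho-c-\ve f_2|\le K(\ve+\|w\|_{L^\infty})\,\ve E .
\ee
If moreover $w$ is slow on $[t_0,T]$, then for every $p$
\be\label{crude}
\|w\|_{\Z^p}+\|e^{\nu\ve x}w\|_{L^2}\le K\tilde E^{1/2}e^{\eta\tau_+}.
\ee
\end{prop}

\begin{proof}
By \eqref{decay} and \eqref{B1}, the derivatives of $b$ at $(\tau,\ve\rho+\ve y)$ are $O(E^2e^{\ga_0\ve|y|})$. Hence $\|F\|_{k,*}+|f_1|+|f_2|\le KE^2$. The bracket in $g_0$ equals
\[
(b-\beta-\ve\beta_1y)R^m+m(b-\beta)R^{m-1}z+b\sum_{j=2}^{m-1}\binom mjR^{m-j}z^j .
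\]
Every term contains a factor $R$. Taylor's formula and \eqref{moser} give
\be\label{gest}
\|g\|_{k-1}+\|g_0\|_{k-1,*}\le K|\dot\rho-c|(\|z\|_k+\ve E)+K\ve^2E+K(\ve+\|w\|_{L^\infty})\|z\|_k .
\ee
Apply $1-\Pi_c$ to \eqref{zeq}, and use $(1-\Pi_c)z_t=\dot c(\partial_c\Pi_c)z$. We get
\be\label{mod}
|\dot c-\ve f_1|+|\dot\rho-c-\ve f_2|\le K|\dot c|\,\|z\|_0+K\|g\|_0 .
\ee
Together with \eqref{gest} for $k=1$ and \eqref{B1}, this gives
\[
|\dot c|+|\dot\rho-c|\le K\ve E+K\ve^{1/2}\|z\|_1\le K\ve .
\]
Hence $\|g\|_{k-1}\le K\ve^2E+K\ve^{1/2}\|z\|_k$. Lemma \ref{lin}, with source $\ve F+g$, now yields $\|z\|_k\le K\ve E$. Inserting this in \eqref{gest}, \eqref{mod} and \eqref{G}, and using $\dot\beta=\ve(b_\tau+\dot\rho b_X)$, we obtain \eqref{in1} and \eqref{in2}.

Since $|\ve\rho|\le K+|\tau|\max I$, estimate \eqref{in1} and the choice of $\nu$ give
\[
\|G(t,\cdot-\rho)\|_{\Z^p}+\|e^{\nu\ve x}G(t,\cdot-\rho)\|_{L^2}\le K\ve E^{1/2}.
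\]
Then \eqref{crude} follows from Lemma \ref{growth}, because $w(t_0)=0$ and $\eta<\ga/2$.
\end{proof}

\section{Description of the interaction}\label{s4}

In this section we follow the solution up to the time $T_\ve$.

\begin{prop}[Formation of the shelf]\label{shelf}
The solution exists on $[t_0,T_\ve]$. On this interval \eqref{B1} holds, $w$ is slow, and
\be\label{par}
|c-C|+\jb\tau^{-1}|\ve\rho-P|\le K\ve .
\ee
Moreover,
\be\label{atT}
\|w(T_\ve)-\ve S(\ve\,\cdot)\|_{L^2}\le K\ve^{3/2}|\log\ve|,\qquad \|w(T_\ve)-\ve S(\ve\,\cdot)\|_{H^2}\le\ve^{5/4}.
\ee
\end{prop}

\subsection{Construction of an approximate solution}
For parameters $(\tau,X,c)$, let $A\in\bigcap_kH^k_\mu$ be the solution of $\B_cA=-\Pi_cF$ with $\Pi_cA=A$. Put
\be\label{G1}
G_1:=\Pi_cF-(mQ_c^{m-1}A)_y=A_{yyy}-cA_y .
\ee
The quantities $F,f_1,f_2,A,G_1$ are linear in $(b_\tau,b_X)$, with coefficients smooth in $(b,c)$. So they and their derivatives in $(\tau,X,c)$ are $O(E^2)$ when $|X-P|\le\ve^{1/2}\jb\tau$ and $c\in I$. Here $A$ is measured in $\|\cdot\|_k$, and $F,G_1$ in $\|\cdot\|_{k,*}$. A bar will denote evaluation at $(\tau,P(\tau),C(\tau))$.

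Fix a smooth function $\chi$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$.

\begin{lem}\label{Y}
The function $Y(\tau,y)=\bar A-S(P(\tau))\chi(y)$ satisfies $\|Y\|_{k,*}+\|Y_\tau\|_{k,*}\le KE^2$.
\end{lem}

\begin{proof}
By \eqref{F} and $\bar f_1=C'$,
\[
\int\bar G_1=\int\bar F-C'\int\overline{\partial_cR}=-\ell'=C\,S(P).
\]
Therefore $Y_{yyy}-CY_y=\bar G_1-S(P)(\chi'''-C\chi')$ has zero integral. It is thus the derivative of a function $H$ with $\|H\|_{k,*}+\|H_\tau\|_{k,*}\le KE^2$. As $Y\in H^k_\mu$, we get $Y_{yy}-CY=H$. Since $\mu<\sqrt C$, this means that $Y=-\frac1{2\sqrt C}e^{-\sqrt C|\cdot|}*H$, and the bounds follow.
\end{proof}

We define
\[
\tilde w(t,x)=\ve S(\ve x)\chi(y)+\ve Y(\tau,y),\qquad r=w-\tilde w,\qquad y=x-\rho(t).
\]
Under \eqref{B1} and for $\tau\le0$, the function $\chi(y)$ is supported in $\{\ve x\le K+c_0\tau\}$. So \eqref{decay} gives
\be\label{wt}
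\|\tilde w\|_{\Z^p}\le K\ve^{1/2}\tilde E^{3/2},\qquad\hbox{and in particular}\qquad \|r(t_0)\|_{H^2}\le K\ve^{3/2}E(\tau_0).
\ee

\subsection{Proof of Proposition \ref{shelf}}
Assume that on $[t_0,T]$, with $T\le T_\ve$, we have \eqref{B1} and
\be\label{B2}
\|r\|_{H^2}\le\ve^{5/4}\tilde E^{1/2}.
\ee
Both hold strictly at $t_0$. We will improve them. They imply
\be\label{sup}
\|w\|_{L^\infty}+\|\tilde w\|_{L^\infty}\le K\ve\tilde E^{1/2},\qquad \|w_x\|_{L^\infty}+\|\tilde w_x\|_{L^\infty}\le K\ve E+K\ve^{5/4}\tilde E^{1/2}.
\ee
In particular $w$ is slow, and the right-hand side of \eqref{in2} is $O(\ve^2E)$.

\medskip\noindent
{\bf Step 1.} \emph{The parameters.} Let $d_1=|c-C|$ and $d_2=|\ve\rho-P|$, as functions of $\tau$. By \eqref{in2} and \eqref{ode},
\[
d_1(\tau)\le K\ve\tilde E+K\int_{\tau_0}^\tau E^2(d_1+d_2),\qquad d_2(\tau)\le K\ve+\int_{\tau_0}^\tau d_1 .
\]
Insert the first inequality in the second, and use $\tau-\sigma\le2\jb{\tau_+}\jb\sigma$. Then $d=(d_1+d_2)/\jb{\tau_+}$ satisfies
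\[
d(\tau)\le K\ve+K\int_{\tau_0}^\tau\jb\sigma^2E(\sigma)^2d(\sigma)\,d\sigma .
\]
Gronwall's lemma gives $d\le K\ve$, and then $d_1\le K\ve$. This proves \eqref{par}.

\medskip\noindent
{\bf Step 2.} \emph{The forcing.} Let $f=z-\ve A$, with parameters $(\ve t,\ve\rho,c)$. Then $\Pi_cf=f$, and \eqref{zeq} gives
\[
\Pi_c\big(f_t-\B_cf-g+\ve\dot A\big)=0 .
\]
We have $\|g\|_{k-1}+\ve\|\dot A\|_{k-1}\le K\ve^2E$, and $\|f(t_0)\|_k\le K\ve E(\tau_0)^2\le K\ve^2E(\tau_0)$. By Lemma \ref{lin}, $\|f\|_k\le K\ve^2E$.

Recall that $\Pi_cF=F-f_1\partial_cR+f_2R_y$. Comparing \eqref{G} with \eqref{G1} and using \eqref{in2}, we get $\|G-\ve G_1\|_{0,*}\le K\ve^2E$. By \eqref{par} we may replace the parameters by $(\tau,P,C)$:
\be\label{GG1}
\|G-\ve\bar G_1\|_{0,*}\le K\ve^2E .
\ee

\medskip\noindent
{\bf Step 3.} \emph{The equation of $r$.} With $S=S(\ve x)$,
\[
\tilde w_t+\tilde w_{xxx}=\ve S(\chi'''-\dot\rho\chi')+\ve(Y_{yyy}-\dot\rho Y_y)+\ve^2Y_\tau+3\ve^2S'\chi''+3\ve^3S''\chi'+\ve^4S'''\chi .
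\]
We have $\dot\rho=C+O(\ve)$. On the support of $\chi'$, $S$ and its derivatives are $O(E^2)$, and $S(\ve x)=S(P)+O(\ve E)$ by \eqref{par}. So by \eqref{G1} the right-hand side equals $\ve\bar G_1+\ve^4S'''\chi$, up to $O(\ve^2E)$ in $\|\cdot\|_{0,*}$.

Up to an error of the same kind, $(b\tilde w^m)_x$ equals $\ve^{m+1}(bS^m)_X\chi^m$. Indeed, each of the other terms contains $Y$, $Y_y$ or $\chi'$. By \eqref{GG1} we conclude that
\[
r_t+r_{xxx}+(Vr)_x=H_1+H_2,\qquad V=b\sum_{j=0}^{m-1}w^j\tilde w^{m-1-j},
\]
where $H_2=-\ve^4S'''\chi-\ve^{m+1}(bS^m)_X\chi^m$ and
\[
\|H_1\|_{0,*}\le K\ve^2E,\qquad \|H_2\|_{L^2}\le K\ve^{5/2}\tilde E .
\]
By \eqref{sup}, $\|V\|_{L^\infty}\le K\ve$ and $\int_{t_0}^T\|V_x\|_{L^\infty}dt\le K$.

\medskip\noindent
{\bf Step 4.} \emph{The $L^2$ estimate.} Let $\psi=2+\tanh(\mu y)$. Then
\[
\frac d{dt}\int\psi r^2=-3\int\psi'r_x^2+\int(\psi'''-\dot\rho\psi'+V\psi'-V_x\psi)r^2+2\int\psi r(H_1+H_2).
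\]
Since $|\psi'''|\le4\mu^2\psi'$ and $\dot\rho\ge c_0$, we have $\psi'''-\dot\rho\psi'+V\psi'\le-\frac12c_0\psi'$. Since $\psi'=\mu\cosh^{-2}(\mu y)$,
\[
2\int\psi rH_1\le\frac{c_0}2\int\psi'r^2+K\|H_1\|_{0,*}^2 .
\]
Therefore
\[
\frac d{dt}\int\psi r^2\le\|V_x\|_{L^\infty}\int\psi r^2+K\ve^4E^2+K\ve^{5/2}\tilde E\|r\|_{L^2}.
\]
We integrate, using \eqref{wt} and $T\le T_\ve$, and obtain
\be\label{rL2}
\|r\|_{L^2}\le K\ve^{3/2}|\log\ve|\,\tilde E .
\ee

\medskip\noindent
{\bf Final step.} By \eqref{crude} and \eqref{wt}, $\|r\|_{\Z^{20}}\le K\ve^{-1/5}\tilde E^{1/2}$. Interpolation with \eqref{rL2} gives $\|r\|_{H^2}\le\ve^{4/3}\tilde E^{1/2}$, which improves \eqref{B2}. Estimates \eqref{in1}, \eqref{sup} and \eqref{par} improve \eqref{B1}. The $H^2$ norm of $u$ stays bounded, so all the estimates extend to $T_\ve$. At that time $E\le\ve^{20}$, so $\|\tilde w-\ve S(\ve\,\cdot)\|_{H^2}\le\ve^{10}$. This proves \eqref{atT}. \qed

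\section{Asymptotics for large times}\label{s5}

\subsection{Uniform bounds for the outgoing equation}
For $M\ge1$, let $\mathcal K_M$ be the set of real Schwartz functions $v$ such that
\be\label{K1}
\int v^2\le M\ve,\qquad \int\Big(\frac12v_x^2-\frac{b_0}{m+1}v^{m+1}\Big)\le M\ve^2 .
\ee
When $m=2$ we also require that $q=-\frac13b_0v$ satisfy
\be\label{K2}
\int(q_{xx}^2+10qq_x^2+5q^4)\le M\ve^{5/2},\qquad \inf\operatorname{spec}(-\partial_x^2+q)\ge-M\ve .
\ee
For $m=2$, equation \eqref{out} reads $q_t+q_{xxx}-6qq_x=0$. Thus the left-hand sides in \eqref{K1} and \eqref{K2} are classical conserved quantities of \eqref{out}. By \eqref{atT}, $w(T_\ve)\in\mathcal K_M$ for some $M$ independent of $\ve$ and $t_0$.

\begin{lem}[The shelf stays slow]\label{apriori}
Let $v$ be a Schwartz solution of $v_t+(v_{xx}+b_0v^m)_x=\Phi$ on an interval $J$ of any length. Suppose that $v(s)\in\mathcal K_M$ for some $s\in J$, and that $\int_J\|\Phi\|_{H^2}\le\ve^4$. Then $v(t)\in\mathcal K_{2M}$ for all $t\in J$, and $v$ is slow on $J$. The constants depend on $M$ but not on $J$.
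\end{lem}

\begin{proof}
{\bf Step 1.} We claim that every $v\in\mathcal K_{2M}$ satisfies
\be\label{static}
\|v_x\|_{L^2}\le K\ve,\qquad\|v\|_{L^\infty}\le K\ve^{3/4},\qquad\hbox{and}\quad\|v_{xx}\|_{L^2}\le K\ve^{5/4}\ \hbox{ if }m=2 .
\ee
The second bound follows from the first. For $m=3,4$, the first follows from \eqref{K1} and the Gagliardo--Nirenberg inequality, which give
\[
\|v_x\|_{L^2}^2\le K\ve^2+K\ve^{\frac{m+3}4}\|v_x\|_{L^2}^{\frac{m-1}2}.
\]

Let $m=2$ and $\kappa=\sqrt{3M\ve}$, so that $-\kappa^2$ lies below the spectrum. The solution of $-\psi''+q\psi=-\kappa^2\psi$ that behaves like $e^{\kappa x}$ at $-\infty$ is then positive. Its logarithmic derivative $\phi=\psi'/\psi$ is such that $\phi-\kappa$ is a Schwartz function. We have
\[
q=\phi'+h,\qquad h:=\phi^2-\kappa^2\ge-\kappa^2,\qquad q'=\phi''+2\phi\phi' .
\]
Since $\int\phi'h=\int\phi'h^2=0$, we find
\[
\int q^2=\int(\phi'^2+h^2),\quad \int q'^2=\int(\phi''^2+4\phi^2\phi'^2-2\phi'^3),\quad \int q^3=\int(\phi'^3+3h\phi'^2+h^3).
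\]
The terms $\phi'^3$ cancel in the energy:
\[
\int\Big(\frac12q'^2+q^3\Big)=\int\Big(\frac12\phi''^2+5\phi^2\phi'^2-3\kappa^2\phi'^2+h^3\Big)\ge\frac14\int q'^2-3\kappa^2\int q^2 .
\]
By \eqref{K1}, $\|q'\|_{L^2}^2\le K\ve^2$. Finally, \eqref{K2} gives
\[
\|q''\|_{L^2}^2\le2M\ve^{5/2}+10\|q\|_{L^\infty}\|q'\|_{L^2}^2\le K\ve^{5/2}.
\]

\medskip\noindent
{\bf Step 2.} As long as $v(t)\in\mathcal K_{2M}$, \eqref{static} shows that the integrals in \eqref{K1} and \eqref{K2} have time derivatives $O(\|\Phi\|_{H^2})$. The same holds for the bottom of the spectrum whenever it is negative. Indeed, it is then a simple eigenvalue, with derivative $\int q_t\psi_0^2$, where $\psi_0$ is the normalized eigenfunction. The KdV part of $q_t$ contributes zero, by the Lax identity.

So each quantity changes by at most $K\ve^4$. By continuity, $v(t)\in\mathcal K_{2M}$ on $J$. For $m=2$, \eqref{static} gives $\|v_x\|_{L^\infty}\le K\ve^{9/8}$, and $v$ is slow.

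\medskip\noindent
{\bf Step 3.} Let $m=3,4$. On an interval $J'\subset J$ of length at most one, put
\[
\mathcal N(v)=\|v\|_{L^\infty_tH^1_x}+\|v_{xx}\|_{L^\infty_xL^2_t}+\|v\|_{L^2_xL^\infty_t}+\|v_x\|_{L^4_tL^\infty_x}.
\]
The smoothing, maximal function and Strichartz estimates of \cite{KPV0} state that $\mathcal N(e^{-t\partial_x^3}f)\le K\|f\|_{H^1}$. H\"older's inequality gives $\|(v^m)_x\|_{L^2_tH^1_x}\le K\mathcal N(v)^m$. By Duhamel's formula,
\[
\mathcal N(v)\le K\ve^{1/2}+K\mathcal N(v)^m .
\]
A continuity argument in the length of $J'$ gives $\mathcal N(v)\le K\ve^{1/2}$. Hence
\[
\ve^{\frac34(m-2)}\int_s^t\|v_x\|_{L^\infty}\le K\ve^{5/4}(1+t-s),
\]
and $v$ is slow.
\end{proof}

\subsection{Global estimates}
We now regard $w$ as a forced solution of the outgoing equation:
\[
w_t+(w_{xx}+b_0w^m)_x=\Phi,\qquad \Phi:=G-\big((b-b_0)w^m\big)_x .
\]

\begin{prop}\label{global}
The solution $u$ exists on $[t_0,\infty)$. On this interval $w$ is slow, and \eqref{in1}, \eqref{crude} and \eqref{par} hold. For $t\ge T_\ve$,
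\be\label{Phi}
w(t)\in\mathcal K_{2M},\qquad \|\Phi(t)\|_{H^2}\le Ke^{-\ga_1\ve t}.
\ee
\end{prop}

\begin{proof}
Assume that \eqref{B1} holds on $[t_0,T]$, with $T>T_\ve$, and that $\int_{T_\ve}^T\|\Phi\|_{H^2}\le\ve^4$. By Lemma \ref{apriori} and Proposition \ref{shelf}, $w(t)\in\mathcal K_{2M}$ on $[T_\ve,T]$ and $w$ is slow on $[t_0,T]$. So Proposition \ref{inner} applies in full.

After $T_\ve$, both $c$ and $C$ vary by at most $K\ve^{20}$, and $|\dot\rho-c|\le K\ve E$. Hence \eqref{par} persists. Together with \eqref{in1} and $\|w\|_{L^\infty}\le K\ve^{3/4}$, this improves \eqref{B1}.

By \eqref{bb0} and \eqref{crude}, for $\tau\ge0$,
\[
\|(b-b_0)w^m\|_{L^2}\le Ke^{(\eta-4\ga_1)\tau},\qquad \|(b-b_0)w^m\|_{H^6}\le Ke^{\eta\tau}.
\]
The $H^3$ norm is therefore at most $Ke^{(\eta-2\ga_1)\tau}$. With \eqref{in1}, this proves \eqref{Phi}. In particular $\int_{T_\ve}^T\|\Phi\|_{H^2}\le K\ve^{19}$, which improves the second assumption. By \eqref{crude} the $H^2$ norm of $u$ is locally bounded, so $T$ is arbitrary.
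\end{proof}

\subsection{The wave operator}

\begin{prop}\label{wave}
Let $p\ge2$ and $\delta>0$. There is a solution $W\in C(\R,\Z^p)$ of \eqref{out} which satisfies \eqref{data}, and such that
\be\label{wW}
\|W(t)\|_{\Z^p}\le\ve^{-1}e^{\eta\ve|t|}\quad(t\in\R),\qquad \|w(t)-W(t)\|_{\Z^p}\le K\ve^{-1/2}e^{-\frac25\ga_1\ve t}\quad(t\ge T_\ve).
\ee
\end{prop}

\begin{proof}
For $n\ge0$ let $s_n=T_\ve+n/\ve$, and let $W_n$ be the solution of \eqref{out} with $W_n(s_n)=w(s_n)$. By \eqref{Phi} and Lemma \ref{apriori}, the $W_n$ are slow on $\R$, uniformly in $n$. By Lemma \ref{growth}(1) and \eqref{crude}, for any fixed $p'$,
\be\label{Wn}
\|W_n(t)\|_{\Z^{p'}}\le Ke^{\eta\ve s_n+\eta\ve|t-s_n|},\qquad t\in\R .
\ee
By Lemma \ref{growth}(3) and \eqref{Phi},
\be\label{Wnw}
\|W_n(t)-w(t)\|_{L^2}\le K\ve^{-1}e^{-\ga_1\ve s_n},\qquad s_n\le t\le s_{n+1}.
\ee
At $t=s_{n+1}$ this bounds $W_n-W_{n+1}$. Propagate this bound by Lemma \ref{growth}(3), and interpolate with \eqref{Wn} for $p'=2p$. We get, for all $t\in\R$,
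\be\label{cauchy}
\|W_{n+1}(t)-W_n(t)\|_{\Z^p}\le K\ve^{-1/2}\exp\Big(-\tfrac12(\ga_1-\eta)\ve s_n+\eta\ve|t-s_n|\Big).
\ee
Since $\eta=\ga_1/100$, the sequence $W_n$ converges in $\Z^p$, locally uniformly in time, to a solution $W$ of \eqref{out}. Moreover,
\be\label{WW0}
\|W(t)-W_0(t)\|_{\Z^p}\le\ve^4e^{\eta\ve|t|}.
\ee
With \eqref{Wn} for $n=0$, this gives the first bound in \eqref{wW}. For the second, let $t\in[s_n,s_{n+1}]$. Sum \eqref{cauchy} over the indices $\ge n$ to bound $W-W_n$. To bound $W_n-w$, interpolate \eqref{Wnw} with \eqref{Wn} and \eqref{crude}.

It remains to identify $W(0)$. The time independent function $\ve S(\ve x)$ is slow, and it solves \eqref{out} up to a forcing $O(\ve^{5/2})$ in $L^2$. By \eqref{atT} and Lemma \ref{growth}(3) on $[0,T_\ve]$,
\[
\|W_0(0)-\ve S(\ve\,\cdot)\|_{L^2}\le K\ve^{3/2}|\log\ve| .
\]
By \eqref{Wn}, the same difference is $O(\ve^{-2/5})$ in $\Z^{p'}$. We apply \eqref{interp} with $p'$ large in terms of $p$ and $\delta$. Together with \eqref{WW0}, this gives \eqref{data}.
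\end{proof}

\section{Proof of the Main Theorems}\label{s6}

\subsection{Proof of Theorem \ref{T1}}
Let $u$ first be the solution starting at $t_0$. We integrate the bounds \eqref{in1} on $\dot c$, $\dot\beta$ and $\dot\rho-c$. There are $c^+$ and $x^+$, with $|x^+|\le K/\ve$, such that for $t\ge0$
\[
|c-c^+|+|\beta-b^+|+\ve|\rho-c^+t-x^+|\le KE .
\]
Here the limit of $\beta$ is $b^+$ by \eqref{par} and \eqref{decay}. Also $|c^+-c_\infty|\le K\ve$ by \eqref{par}. Take $W$ from Proposition \ref{wave}, with $p+1$ in place of $p$. Then \eqref{scat} holds for $t\ge T_\ve$, with $\ga_*=\ga_1/5$.

For $\tau\le0$, \eqref{ode} and \eqref{decay} give $|C-1|+|P-\tau|+|b(\tau,P)-1|\le KE$. Integrating \eqref{in1} from $t_0$ and using \eqref{crude}, we get
\be\label{past}
\|u(t)-Q(\cdot-t)\|_{H^1}\le K\ve^{-1}e^{\ga\ve t/2},\qquad t_0\le t\le0 .
\ee

Now fix $\ve$ and let $t_0\to-\infty$. On compact time intervals, $u$ and $W$ are bounded in $\Z^{p+1}$, and their time derivatives are bounded in $L^2$. The embedding $\Z^{p+1}\subset\Z^p$ is compact. So along a sequence, $u$ and $W$ converge in $\Z^p$, locally uniformly in time, and $c^+$, $x^+$ converge. The limits solve \eqref{eq} and \eqref{out}. They satisfy \eqref{scat}, \eqref{data}, and \eqref{past} for all $t\le0$. \qed

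\subsection{Proof of Theorem \ref{T2}}
We use the classical theorem on the emergence of solitons; see Eckhaus--Schuur \cite{ES} and Grunert--Teschl \cite{GT}, whose hypotheses are weaker than the following ones. Let $q\in C(\R,\Z^{10})$ solve $q_t+q_{xxx}-6qq_x=0$. Let $-\kappa_1^2<\dots<-\kappa_N^2$ be the negative eigenvalues of $L=-\partial_x^2+q(0)$, which are finite in number. Then there are $x_j$ such that, for every $\sigma>0$,
\[
\lim_{t\to+\infty}\ \sup_{x\ge\sigma t}\Big|q(t,x)+\sum_{j=1}^N2\kappa_j^2\cosh^{-2}\big(\kappa_j(x-4\kappa_j^2t-x_j)\big)\Big|=0 .
\]
Apply this to $q=-\frac13b_0W$. Together with \eqref{scat}, it gives \eqref{resol} with $c_j=4\kappa_j^2$.

Write $q(0,x)=-\ve U(\ve x)+q_1(x)$. By \eqref{data} and the Gagliardo--Nirenberg inequality on unit intervals,
\[
\|q_1\|_{L^2}\le K\ve^{\frac32-\delta},\qquad |q_1(x)|\le K\ve^{\frac32-\delta}\jb{\ve x}^{-3}.
\]
Fix $\vartheta>0$. In the variable $X=\ve x$, and for small $\ve$,
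\[
-\ve\partial_X^2-U-\vartheta\jb X^{-3}\ \le\ \ve^{-1}L\ \le\ -\ve\partial_X^2-U+\vartheta\jb X^{-3}.
\]
Apply Lemma \ref{weyl} to both sides, with $h=\sqrt\ve$ and $e=s/4$, and let $\vartheta\to0$. This proves (2). The case $s=0$ is (1).

For (3), let $L_0=L-q_1$. For $\psi\in H^1$,
\[
\Big|\int q_1\psi^2\Big|\le\|q_1\|_{L^2}\|\psi\|_{L^2}^{3/2}\|\psi'\|_{L^2}^{1/2}\le K\ve^{\frac34-\delta}\big(\|\psi'\|_{L^2}^2+\ve\|\psi\|_{L^2}^2\big).
\]
Thus $\pm q_1\le K\ve^{\frac34-\delta}(L_0+K\ve)$ as quadratic forms. The min-max values of $L_0$ are the numbers $-\ve e_j\in[-K\ve,0]$. Those of $L$ are the numbers $-c_j/4$. Hence they differ by at most $K\ve^{\frac74-\delta}$, which proves (3).

For (4), we have $\int Q_c^2=6c^{3/2}$ and $c_1\le K\ve$. By (1), (2) and dominated convergence,
\[
\frac1\ve\sum_jc_j^{3/2}=\frac32\int_0^\infty s^{1/2}\sqrt\ve\,\#\{c_j>\ve s\}\,ds\longrightarrow\frac3{2\pi}\int_\R\int_0^\infty s^{1/2}\Big(U-\frac s4\Big)_+^{1/2}ds\,dX=\frac32\int U_+^2 .
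\]
Multiplying by $6b_0^{-2}$ gives the first limit. As $t\to+\infty$, the new solitons separate from each other, and $\mathcal R$ tends to zero uniformly around each of them. So by \eqref{scat} and the conservation of $\|W\|_{L^2}$,
\[
\lim_{t\to+\infty}\|\mathcal R(t)\|_{L^2}^2=\|W(0)\|_{L^2}^2-\sum_j\|b_0^{-1}Q_{c_j}\|_{L^2}^2 .
\]
Since $\ve^{-1}\|W(0)\|_{L^2}^2\to\int S^2$, the second limit follows. \qed

\subsection{Proof of Theorem \ref{T3}}
\emph{Cubic case.} The function $v=\sqrt{b_0/2}\,W$ solves $v_t+v_{xxx}+6v^2v_x=0$. For real $U\in L^1$ and $\operatorname{Im}\zeta\ge0$, consider the Zakharov--Shabat system
\be\label{ZS}
\psi_1'=-i\zeta\psi_1+U\psi_2,\qquad\psi_2'=-U\psi_1+i\zeta\psi_2,\qquad e^{i\zeta X}\psi\to(1,0)\ \hbox{ as }X\to-\infty .
\ee
Let $J_U(\zeta)=\lim_{X\to+\infty}e^{i\zeta X}\psi_1$. By the Volterra series, $J_U$ is continuous on the closed half plane, analytic inside, and tends to $1$ at infinity. It depends continuously on $U\in L^1$, uniformly in $\zeta$. Also $J_U(-\bar\zeta)=\overline{J_U(\zeta)}$.

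We use a special case of the theorem of Chen and Liu \cite{CL}. Suppose that $v(0)\in H^2$ and $xv(0)\in L^2$. Suppose also that the zeros of $J_{v(0)}$ in the closed half plane are $i\kappa_1,\dots,i\kappa_N$, all simple and with $\kappa_j>0$. Then, as $t\to+\infty$, $v(t)$ is a sum of $N$ solitons $\pm2\kappa_j\cosh^{-1}(2\kappa_j(x-4\kappa_j^2t-x_j))$ and of a term that tends to zero in $L^\infty(\R)$.

Let $U=\sqrt{b_0/2}\,S$ and $U_\ve(X)=\ve^{-1}v(0,X/\ve)$. Then $J_{v(0)}(\ve\zeta)=J_{U_\ve}(\zeta)$, and $\|U_\ve-U\|_{L^1}\le K\ve^{1-\delta}$ by \eqref{data}. By \eqref{S},
\[
\int S=\ell(-\infty)-\ell(+\infty)=\sqrt2\,\pi\big(1-(b^+)^{-1/2}\big),\qquad\hbox{so that}\quad\|U\|_{L^1}=\pi\alpha .
\]
By Lemma \ref{zs}, $J_U$ has exactly $N$ zeros in the closed half plane. They are simple and lie on the positive imaginary axis. By Rouch\'e's theorem, $J_{U_\ve}$ has one simple zero near each of them, and no others. The symmetry $\zeta\mapsto-\bar\zeta$ keeps these zeros on the axis. The theorem of \cite{CL} and \eqref{scat} now give (1).

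\medskip\noindent
\emph{Quartic case.} Tao \cite{T} proved that $H^1$ solutions of the quartic equation whose data are small in $\dot H^{-1/6}$ scatter in $H^1$ to a solution of the Airy equation. By Sobolev embedding and \eqref{data},
\[
\|W(0)\|_{\dot H^{-1/6}}\le K\|W(0)\|_{L^{3/2}}\le K\ve^{1/3}.
\]
So this result applies to $b_0^{1/3}W$, and (2) follows from \eqref{scat}. \qed

\appendix
\section{Proof of Lemma \ref{growth}}\label{AA}

Let $D=\ve^{\frac34(m-2)}\|w_x\|_{L^\infty}+\ve^{3/2}$, so that $\int_s^tD\le K+K\ve^{9/8}(t-s)$. Write
\[
(bw^m)_x=Vw_x+\ve b_Xw^m,\qquad V=mbw^{m-1}.
\]
Then $\|V_x\|_{L^\infty}\le KD$ and $\|V\|_{H^k}\le K\|w\|_{L^\infty}^{m-2}\|w\|_{H^k}$. We use the standard commutator estimate
\[
\|[\partial_x^k,V]w_x\|_{L^2}\le K\big(\|V_x\|_{L^\infty}\|w\|_{H^k}+\|V\|_{H^k}\|w_x\|_{L^\infty}\big).
\]
It gives
\be\label{Hk}
\Big|\frac d{dt}\|w\|_{H^k}\Big|\le KD\|w\|_{H^k}+\|G\|_{H^k}.
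\ee
For a weight $\Omega(x)$, integration by parts yields
\be\label{kato}
\frac d{dt}\int\Omega w^2=-3\int\Omega'w_x^2+\int\Omega'''w^2+\frac2{m+1}\int(m\Omega'b-\ve\Omega b_X)w^{m+1}+2\int\Omega wG .
\ee
For $\Omega=\jb{\ve x}^{2p}$ and for $\Omega=e^{2\nu\ve x}$, the second and third terms are $O(\ve^{3/2})\int\Omega w^2$. For the exponential weight the first term is nonpositive. This proves (2).

Now let $\Omega=\jb{\ve x}^{2p}$. On a unit interval $J$, for every $\theta>0$,
\[
\|w_x\|_{L^2(J)}^2\le\theta\|w\|_{L^2(J)}^2+K\theta^{1-2p}\|w\|_{H^{2p}(J)}^2 .
\]
Take for $\theta$ a small multiple of the value of $\jb{\ve x}$ at the center of $J$. Use $|\Omega'|\le K\ve\jb{\ve x}^{2p-1}$ and sum over $J$. Then \eqref{kato} gives
\[
\Big|\frac d{dt}\int\Omega w^2\Big|\le\eta\ve\int\Omega w^2+K_1\ve\|w\|_{H^{2p}}^2+2\Big|\int\Omega wG\Big| .
\]
The quantity $\mathcal M=(\int\Omega w^2+K_1\eta^{-1}\|w\|^2_{H^{2p}})^{1/2}$ is equivalent to $\|w\|_{\Z^p}$. By \eqref{Hk},
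\[
|\dot{\mathcal M}|\le\big(\tfrac12\eta\ve+KD\big)\mathcal M+K\|G\|_{\Z^p}.
\]
Gronwall's lemma gives (1).

For (3), the difference $r=w-\hat w$ solves $r_t+r_{xxx}+(\hat Vr)_x=G-\hat G$, with $\hat V=b\sum_{j=0}^{m-1}w^j\hat w^{m-1-j}$. Hence
\[
\Big|\frac d{dt}\|r\|_{L^2}\Big|\le\|\hat V_x\|_{L^\infty}\|r\|_{L^2}+\|G-\hat G\|_{L^2}.
\]
Both functions are slow, so $\int_s^t\|\hat V_x\|_{L^\infty}\le K+K\ve^{9/8}(t-s)$. We conclude by Gronwall's lemma. \qed

\section{Two spectral lemmas}

The first lemma is the classical Weyl law, including the threshold $e=0$.

\begin{lem}\label{weyl}
Let $V$ be continuous with $|V|\le K\jb X^{-3}$, and let $e\ge0$. Let $n(h)$ be the number of eigenvalues of $-h^2\partial_X^2-V$ below $-e$. Then $h\,n(h)\to\frac1\pi\int(V-e)_+^{1/2}$ as $h\to0$.
\end{lem}

\begin{proof}
We use Dirichlet--Neumann bracketing. Cut $[-X_0,X_0]$ into short intervals. Their contribution to $h\,n(h)$ lies, in the limit, between lower and upper Riemann sums for the integral over $[-X_0,X_0]$. Cut $\{X_0\le|X|\le h^{-3}\}$ into dyadic intervals. With Neumann conditions these contribute at most $Kh^{-1}X_0^{-1/2}+K|\log h|$ eigenvalues. On each remaining half line the Dirichlet operator is nonnegative by Hardy's inequality, so the Neumann operator has at most one negative eigenvalue. Let $h\to0$, refine the partition, and let $X_0\to\infty$.
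\end{proof}

The second lemma is essentially due to Klaus and Shaw.

\begin{lem}\label{zs}
Let $U$ be a real Schwartz function of constant sign, with $\|U\|_{L^1}=\pi\alpha$. Suppose that $\alpha<\frac12$, or that $|U|$ has a single hump and $\alpha-\frac12\notin\mathbb Z$. Then $J_U$ has no real zeros. It has exactly $\lfloor\alpha+\frac12\rfloor$ zeros in the open upper half plane, all simple and purely imaginary.
\end{lem}

\begin{proof}
Since $J_{-U}=J_U$, we may assume $U\ge0$. The zeros in the open half plane are the eigenvalues of \eqref{ZS}. By \cite{KS1,KS2}, there are none if $\|U\|_{L^1}\le\frac\pi2$. For a single hump they are simple and purely imaginary, and their number is the largest integer $N$ with $(2N-1)\frac\pi2<\|U\|_{L^1}$.

It remains to exclude real zeros. First, $J_U(0)=\cos\pi\alpha\ne0$. By symmetry we may then take $\zeta>0$. The unit vector
\[
n=\big(2\operatorname{Re}\psi_1\bar\psi_2,\ 2\operatorname{Im}\psi_1\bar\psi_2,\ |\psi_1|^2-|\psi_2|^2\big)
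\]
solves $n'=2n\times(0,U,\zeta)$ and starts from $(0,0,1)$. The condition $J_U(\zeta)=0$ means that $n$ tends to $(0,0,-1)$ at $+\infty$.

The angle between $n$ and $(0,0,1)$ changes at speed at most $2U$. This settles the case $\alpha<\frac12$. For a single hump, consider the angle between $n$ and the axis $(0,U,\zeta)$. The rotation of $n$ about the axis does not change this angle. So it varies at most by the total variation of the direction of the axis, which is $2\arctan(\max U/\zeta)<\pi$. The axis points to $(0,0,1)$ at both ends. Hence $n$ cannot tend to $(0,0,-1)$.
\end{proof}

\end{document}
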